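# COUNTING THE NONZERO COEFFICIENTS OF HALF-INTEGRAL WEIGHT MODULAR FORMS MODULO $\ell$

Claude

*Autonomous unpublished manuscript*

## 1. INTRODUCTION

For an odd prime $\ell$, the Cohen–Lenstra heuristics predict that a positive proportion of imaginary quadratic fields have class number prime to $\ell$. Davenport and Heilbronn [D-H] confirmed this for $\ell=3$. For general $\ell$, Hartung [Ha] found infinitely many such fields, and Kohnen and Ono [K-O] found $\gg\sqrt X/\log X$ of them with discriminant at most $X$ in absolute value.

These are results about one modular form. Put $q:=e^{2\pi iz}$, $\Theta(z):=\sum_{n\in\mathbb Z}q^{n^2}$, and $\Theta^3(z)=\sum r(n)q^n$. For square-free $m>3$, Gauss showed that

$$r(m)=\begin{cases}12h(-4m)&\text{if } m\equiv1,2\pmod 4,\\ 24h(-m)&\text{if } m\equiv 3\pmod 8,\\ 0&\text{if } m\equiv7\pmod 8.\end{cases}\tag{1}$$

Now let $g(z)=\sum c(n)q^n$ be any form of half-integral weight with algebraic integer coefficients. Ono and Skinner [O-S, Theorem 1] proved that if $g$ is a "good" eigenform, then for all but finitely many $\ell$ the coefficient $c(m)$ is an $\ell$-adic unit for infinitely many square-free $m$. Bruinier [Br] gave another approach that does not need goodness.

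Later work counts the unit coefficients with $n\le X$. For cusp forms whose reduction is not supported on finitely many square classes, Bruinier and Ono [B-O] obtained $\gg\sqrt X/\log X$. Bellaïche, Green and Soundararajan [B-G-S] obtained $\gg\sqrt X/\log\log X$ for every form with non-constant reduction. The exponent $1/2$ persists in recent extensions such as [Ho], and it is sharp for $\Theta$. Dicks [Di] suggested that only forms supported on finitely many square classes come close to it.

We prove this with a power gain. Theorem 1 in §2 states that, for every prime $\ell$ and every $g$ whose reduction is not supported on finitely many square classes,

$$\#\{n\le X:\ |c(n)|_\ell=1\}\ \ge\ X^{\frac34-\epsilon}\qquad\text{for all large }X.$$

The form need not be cuspidal or an eigenform, and $\ell$ may divide the level.

For square-free indices we obtain the same exponent along a sequence of scales. Call a set $\mathcal K$ of positive integers **abundant** if, for every $\epsilon>0$ and every sufficiently large $X$, there is a $Y$ with

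$$X^{\frac12-\epsilon}\le Y\le X\qquad\text{and}\qquad\#(\mathcal K\cap[1,Y])\ge Y^{\frac34-\epsilon}.$$

In particular, $\sum_{m\in\mathcal K}m^{-s}$ then diverges for every $s<\frac34$. By an eigenform we mean a form with Nebentypus that is an eigenvector of every $T(p^2)$.

**Corollary 1.** *Let $g(z)=\sum c(n)q^n$ be an eigenform of half-integral weight whose coefficients are integers of a number field, and let $\ell$ be prime. The set of square-free $m$ with $|c(m)|_\ell=1$ is either finite or abundant. If $g$ is good in the sense of [O-S], it is abundant for all but finitely many $\ell$.*

**Corollary 2.** *For every prime $\ell\ge5$, the square-free $m$ for which $\mathbb Q(\sqrt{-m})$ has class number prime to $\ell$ form an abundant set.*

For a fundamental discriminant $D$, let $D_0$ be $|D|$ if $D$ is odd and $|D|/4$ otherwise.

**Corollary 3.** *Let $f$ be a newform of weight $2k$ with trivial Nebentypus, let $f_D$ denote its quadratic twists, and let $\Omega$ be a period for $f$ in the sense of [O-S]. For all but finitely many $\ell$, the integers $D_0$ for which*

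$$(-1)^kD>0\qquad\text{and}\qquad\left|\frac{L(f_D,k)D_0^{k-\frac12}}{\Omega}\right|_\ell=1$$

*form an abundant set.*

The method is as follows. For $b=b_1b_2$ with $b_1\approx b_2$, we arrange the terms of $g|U_b$ in a matrix according to their exponents modulo $b_1$ and modulo $b_2$. Roughly speaking, if $g$ is sparse modulo $\ell$, then this matrix has rank close to $\sqrt b$. Sturm's bound, applied to its minors, then gives about $\sqrt b$ unit coefficients whose indices are small multiples of $b$. We enlarge $b$ two primes at a time, and summing over $b\approx\sqrt X$ gives $X^{3/4}$.

Several ingredients come from earlier work. Kohnen and Ono [K-O] used Sturm's bound with $U_p$ to get one coefficient for each prime $p$. The link between quadratic twists, expansions at other cusps and $T(p^2)$ was exploited by Bruinier [Br]. The observation on matrices of maximal rank in Lemma 4 is due to Flanders [Fl], and the use of the large sieve to count exceptional characters goes back to Linnik.

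## 2. RESULTS

Let $M_{k+\frac12}(N)$ be the space of holomorphic forms of weight $k+\frac12$ on $\Gamma_1(4N)$. Fix an extension $|\cdot|_\ell$ of the $\ell$-adic absolute value to $\overline{\mathbb Q}$, with valuation ring $\mathcal O$ and residue field $\mathbb F$. A form is *integral* if its coefficients lie in $\mathcal O$ and in some number field. A bar denotes reduction, and the *order* of an integral form is the least exponent of $q$ in its reduction. As usual, $\sum c(n)q^n|U_d=\sum c(dn)q^n$.

For $g=\sum c(n)q^n$ put

$$S:=\{n\ge1:\ |c(n)|_\ell=1\},\qquad S(X):=\#(S\cap[1,X]).$$

The *kernel* of $n\ge 1$ is the square-free $m$ for which $n/m$ is a square.

**Definition 1.** *The form $g$ is **non-degenerate at $\ell$** if the elements of $S$ have infinitely many different kernels.*

A degenerate form has $S(X)\ll\sqrt X$, so the hypothesis of the following theorem is necessary.

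**Theorem 1.** *Let $g(z)=\sum_{n\ge0}c(n)q^n\in M_{k+\frac12}(N)$ have coefficients in the ring of integers of a number field $K$. If $g$ is non-degenerate at the prime $\ell$, then for every $\epsilon>0$ and all sufficiently large $X$,*

$$S(X)\ge X^{\frac34-\epsilon}.$$

*Proof.* Suppose first that $\ell=2$. Then $g$ is congruent to the integral weight form $g\Theta$, and some element of $S$ has odd valuation at a prime not dividing $2N$. In this situation [B-G-S, Lemma 5] gives an integer $u$ with $up\in S$ for a positive density of primes $p$. Hence $S(X)\gg X/\log X$. From now on $\ell$ is odd.

Put $\kappa:=k+\frac12$, $M:=4N\ell$ and $\Gamma:=\Gamma_1(M)$. A square-free positive integer is *admissible* if all its prime factors are $\equiv1\pmod M$. Write $\gamma=\left(\begin{smallmatrix}\gamma_1&\gamma_2\\ \gamma_3&\gamma_4\end{smallmatrix}\right)$, and let $\Gamma^0(d)$ be the group defined by $d\mid\gamma_2$. In weight $\lambda\in\frac12\mathbb Z$, the group $\Gamma$ acts by $f|\gamma=j(\gamma,z)^{-2\lambda}f(\gamma z)$, where

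$$j(\gamma,z)=\frac{\Theta(\gamma z)}{\Theta(z)}=\left(\frac{\gamma_3}{\gamma_4}\right)(\gamma_3z+\gamma_4)^{1/2}.$$

For admissible $d$ and $\gamma\in\Gamma\cap\Gamma^0(d)$, put $\gamma':=\left(\begin{smallmatrix}\gamma_1&\gamma_2/d\\ d\gamma_3&\gamma_4\end{smallmatrix}\right)$. Then

$$(\gamma z)/d=\gamma'(z/d),\qquad j(\gamma',z/d)=\left(\frac d{\gamma_4}\right)j(\gamma,z).\tag{2}$$

We use four standard facts.

(F1) If $(n,M)=1$, $f$ is an integral form on $\Gamma(Mn)$, and $\gamma\in\Gamma$, then $f|\gamma$ is integral, and it reduces to zero if and only if $f$ does. In integral weight this is the $q$-expansion principle [D-R, VII.3.12]. It applies because $\gamma\in\Gamma_0(\ell^i)$, where $\ell^i\,\|\,Mn$. In half-integral weight, multiply by $\Theta$, which is a unit of $\mathbb Z[[q]]$.

(F2) An integral form of weight $\lambda\in\mathbb Z$ on $\Gamma$ with nonzero reduction has order at most $C\lambda$, where $C=[SL_2(\mathbb Z):\Gamma]/12$ (Sturm [St]).

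(F3) If $h$ has weight $\kappa$ on $\Gamma$ and $d$ is admissible, then $(h|U_d)|\gamma=\left(\frac d{\gamma_4}\right)h|U_d$ for $\gamma\in\Gamma\cap\Gamma_0(d)$ [Sh, Proposition 1.5].

(F4) For an admissible prime $p$, the operator $T(p^2)$ acts on forms $h=\sum c_h(n)q^n$ of weight $\kappa$ on $\Gamma$ by

$$h|T(p^2)=\sum_n\Big(c_h(p^2n)+\Big(\frac np\Big)p^{k-1}c_h(n)+p^{2k-1}c_h(n/p^2)\Big)q^n$$

[Sh, Theorem 1.7]. The same theorem at level $Md$ gives $h|U_d|T(p^2)=h|T(p^2)|U_d$ when $dp$ is admissible. The powers of $p$ in the formula reduce to $1$.

Let $\mathcal M$ be the set of reductions of forms of weight $\kappa$ on $\Gamma$ with coefficients in $K\cap\mathcal O$. It is a finite vector space on which these $T(p^2)$ act. Put $H:=\#\mathrm{End}(\mathcal M)$.

**Lemma 1.** *There is an even $\nu\ge2$ such that $tu^\nu\in S$ whenever $t\in S$ and $u\nmid t$ is an admissible prime.*

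*Proof of Lemma 1.* In $\mathrm{End}(\mathcal M)$ put $T=T(u^2)$, $R_0=1$, $R_1=T-\left(\frac tu\right)$, and $R_{i+1}=TR_i-R_{i-1}$. By (F4) and induction, the $tu^{2i}$-th coefficient of any $\bar h\in\mathcal M$ is the $t$-th coefficient of $\bar h|R_i$. The map $(R,R')\mapsto(R',TR'-R)$ permutes a set of $H^2$ elements, so $R_i=1$ for $i=(H^2)!$. Take $\nu=2\cdot(H^2)!$.

Q.E.D. Lemma 1

**Lemma 2.** *Let $Q\mid n$ and $(n,M)=1$. Let $\mathcal F$ be a finite set of integral forms of weight $\lambda$ on $\Gamma(Mn)$, not all reducing to zero. If the $\mathcal O$-span of $\mathcal F$ is stable under $\Gamma\cap\Gamma_0(Q)$, then some member of $\mathcal F$ has order at most $C\lambda[\Gamma:\Gamma\cap\Gamma_0(Q)]$.*

*Proof of Lemma 2.* Let $f\in\mathcal F$ have the least order $\omega$, and put $I=[\Gamma:\Gamma(Mn)]$. The product of $(f|\gamma)^2$ over $\gamma\in\Gamma(Mn)\backslash\Gamma$ has weight $2\lambda I$ on $\Gamma$. By (F1) it is integral with nonzero reduction. The forms $f|\gamma$ with $\gamma\in\Gamma_0(Q)$ have order at least $\omega$, and the others have order at least $0$. So (F2) gives $2\omega I/[\Gamma:\Gamma\cap\Gamma_0(Q)]\le2C\lambda I$.

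Q.E.D. Lemma 2

It is essential that this bound is independent of $n$. We now construct the forms to which it will be applied.

Let $a$ be a prime and let $ad$ be admissible. For an integral form $h$ of weight $\kappa$ on $\Gamma$, put

$$h_{a,d}(z):=(h|U_d)\Big(\frac z{ad}\Big)=\sum_nc_h(dn)q^{n/ad}.$$

By (F3) and (2),

$$h_{a,d}|\gamma=\left(\frac a{\gamma_4}\right)h_{a,d}\qquad\text{for }\gamma\in\Gamma\cap\Gamma^0(ad).\tag{3}$$

In the same way, $h_{1,d}(z):=(h|U_d)(z/d)$ is invariant under $\Gamma\cap\Gamma^0(d)$.

Write $\mathbb P(d):=\mathbb P^1(\mathbb Z/d)=\prod_{p\mid d}(\mathbb Z/p\cup\{\infty\})$, where $x=(1:x)$ and $\infty=(0:1)$. The group $\Gamma$ acts on it from the right. The points of $\mathbb Z/d\subset\mathbb P(d)$ are called *finite*.

For $x\in\mathbb P(d)$ and $w\in\mathbb P(a)$, choose $\gamma_{x,w}\in\Gamma$ as follows. Modulo each $p\mid ad$, it is $\left(\begin{smallmatrix}1&y\\0&1\end{smallmatrix}\right)$ if the $p$-component of $(x,w)$ is $y\in\mathbb Z/p$, and it is $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ if that component is $\infty$. Define

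$$h_{a,d}[x,w]:=h_{a,d}|\gamma_{x,w}.$$

By (3) and (F1), this is an integral form on $\Gamma(Mad)$ that does not depend on the choice of $\gamma_{x,w}$.

**Lemma 3.**

(i) *For $\gamma\in\Gamma$ we have $h_{a,d}[x,w]\,|\gamma=\pm h_{a,d}[x\gamma,w\gamma]$, with a sign depending only on $a$, $w$ and $\gamma$.*

(ii) *Let $x$ be finite. If $w$ is finite, then $h_{a,d}[x,w]=h_{a,d}(z+y)$, where $y\equiv x\pmod d$ and $y\equiv w\pmod a$. Moreover $h_{a,d}[x,\infty]=\pm a^{\kappa}h_{1,d}(az+ax)$, with a sign independent of $x$.*

(iii) *If $p$ is prime and $adp$ is admissible, then*

$$\sum_{v\in\mathbb P(p)}h_{a,dp}[(x,v),w]=p\,\big(h|T(p^2)\big)_{a,d}[x,w].$$

*Proof of Lemma 3.* We have $\gamma_{x,w}\gamma=\delta\,\gamma_{x\gamma,w\gamma}$ with $\delta\in\Gamma\cap\Gamma^0(ad)$, and $\delta$ modulo $a$ depends only on $w$ and $\gamma$. So (i) follows from (3).

The first assertion of (ii) is immediate. For the second, let $\gamma=\gamma_{0,\infty}$, so that $a\mid\gamma_1$. Then $(\gamma z)/a=\delta(az)$, where

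$$\delta=\begin{pmatrix}\gamma_1/a&\gamma_2\\ \gamma_3&a\gamma_4\end{pmatrix}\in\Gamma\cap\Gamma^0(d).$$

Since $j(\delta,az)^2=a\,j(\gamma,z)^2$, this proves the formula for $x=0$. For other $x$, translate by an integer that is $\equiv x\pmod d$ and $\equiv0\pmod a$.

By (i), it suffices to prove (iii) for $x=w=0$. Put $f=h|U_d$ and

$$\psi(z):=(f|U_p)(z/p)=\frac1p\sum_{i\bmod p}f\Big(\frac{z+pi}{p^2}\Big),$$

so that $h_{a,dp}(z)=\psi(z/ad)$. The matrices $\gamma_{(0,v),0}$ are $\equiv1\pmod{ad}$. Apply (2) to them with $ad$ in place of $d$, obtaining matrices $\gamma'_v$. The left side of (iii) becomes $\sum_v(\psi|\gamma_v')(z/ad)$.

The matrices $\left(\begin{smallmatrix}1&pi\\0&1\end{smallmatrix}\right)\gamma'_v$ have diagonal entries $\equiv1\pmod{Md}$, and they represent the $p^2+p$ cosets of $\Gamma_0(Md)\cap\Gamma^0(p^2)$ in $\Gamma_0(Md)$. By the double coset definition of $T(p^2)$, the translates of $f(z/p^2)$ by these matrices sum to $p^2f|T(p^2)$. Hence $\sum_v\psi|\gamma'_v=p\,f|T(p^2)$, and (F4) gives (iii).

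Q.E.D. Lemma 3

The next lemma turns sparsity into rank. A *$(b_1,b_2)$-matching* is a set of integers that are distinct modulo $b_1$ and also distinct modulo $b_2$. The *generic rank* of a finite family of matrices is the rank of their linear combination with indeterminate coefficients. Over an infinite field, it is the largest rank of a linear combination.

**Lemma 4.** *Let $X$ be large, let $Y\le X$, and let $\beta(n)\in\mathbb F$ for $n\ge0$. Suppose that $\{n\le Y:\beta(n)\ne0\}$ has at most $E_0$ elements and contains a $(b_1,b_2)$-matching of size $m\ge1$. Then any set of at least $1000(E_0/m)\log^2X$ odd primes contains a prime $a$ for which the matrices*

$$B_\sigma:=\Bigg(\sum_{\substack{n\equiv r_1\ (b_1),\ n\equiv r_2\ (b_2)\\ n\equiv\sigma\ (a)}}\beta(n)\xi^n\Bigg)_{r_1\in\mathbb Z/b_1,\ r_2\in\mathbb Z/b_2}\qquad(\sigma\in\mathbb Z/a)$$

*over $\mathbb F((\xi))$ have generic rank greater than $m/(16\log X)$.*

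*Proof of Lemma 4.* Form a bipartite multigraph whose vertices are the rows and columns. Each $n\le Y$ with $\beta(n)\ne0$ is an edge joining row $n\bmod b_1$ to column $n\bmod b_2$. Put $\mu=m/(8\log X)$.

Whenever some set of at most $\mu$ vertices meets at least a quarter of the remaining edges, delete those vertices. During the first $\lfloor4\log X\rfloor$ rounds at most $m/2$ vertices are deleted, so some edge of the matching survives. That many rounds would, however, leave at most $(X+1)(3/4)^{\lfloor4\log X\rfloor}<1$ edges. The process therefore stops earlier, at a graph with $1\le E\le E_0$ edges in which

$$\text{every set of at most $\mu$ vertices meets fewer than $E/4$ edges.}\tag{4}$$

Restrict the matrices to the surviving rows and columns. This cannot increase the generic rank.

At most $\mu$ vertices have degree above $2E_0/\mu$. By (4), at least $3E/4$ edges avoid them, and each such edge shares a vertex with at most $4E_0/\mu$ others. Call an edge *isolated* for $a$ if no other edge sharing a vertex with it is congruent to it modulo $a$. The difference of two edges has at most $\log X$ odd prime factors. So each of the edges just described is isolated for all but $32(E_0/m)\log^2X$ odd primes. By averaging, we may choose $a$ so that at least $2E/3$ edges are isolated.

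Let $B$ be a linear combination of the $B_\sigma$ of largest rank $\rho$, and suppose that $2\rho\le\mu$. Let the rows of $L$ be a basis of the left kernel of $B$, and let the columns of $L'$ be a basis of its right kernel. Then

$$LB_\sigma L'=0\qquad\text{for all }\sigma.\tag{5}$$

Indeed, take bases in which $B=\mathrm{diag}(1_\rho,0)$. Each entry of the lower right block of $B_\sigma$ is the coefficient of $x$ in a $(\rho+1)$-minor of $B+xB_\sigma$, and these minors vanish identically.

Normalize $L$ using a maximal minor of least valuation. By Cramer's rule, $L$ then has entries in $\mathbb F[[\xi]]$, and it becomes the identity matrix when a set $I$ of $\rho$ coordinates is removed. Normalize $L'$ in the same way, with a set $J$ of $\rho$ coordinates.

Up to terms of exponent greater than $Y$, write $B_\sigma$ as $B'_\sigma+B''_\sigma$. Here $B''_\sigma$ collects the edges $n\equiv\sigma\pmod a$ that meet $I\cup J$, and $B'_\sigma$ collects the other edges in that class. By (5), up to terms of exponent greater than $Y$, the matrix $-LB''_\sigma L'$ equals $B'_\sigma$ with the rows $I$ and columns $J$ removed.

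Consider the square submatrix of $-LB''_\sigma L'$ on the rows and columns of the isolated edges of $B'_\sigma$. Its diagonal entries have valuation at most $Y$ and its other entries have valuation greater than $Y$, so it is nonsingular. On the other hand, the rank of $B''_\sigma$ is at most its number of edges.

Summing over $\sigma$, the number of isolated edges avoiding $I\cup J$ is at most the number of edges meeting $I\cup J$. By (4) this gives $\frac23E-\frac14E\le\frac14E$, which is false. Hence $\rho>\mu/2$.

Q.E.D. Lemma 4

Fix $0<\epsilon<\frac14$, let $X$ be large, and put

$$P:=X^{\epsilon/(3\nu+13)},\qquad X_0:=X/(2P)^4.$$

We write $A\lesssim B$, or $B\gtrsim A$, for $A\ll B(\log X)^{O(1)}$. All implied constants depend only on $g$, $\ell$, $\epsilon$, and an integer $j$ that will be bounded in terms of these. A positive integer up to $X$ has $O(1)$ prime factors exceeding $P$.

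**Lemma 5.** *There is a set $\mathcal P$ of $\gg P/\log P$ admissible primes in $(P,2P]$ with the following properties. Call $t$ **balanced** if $\left(\frac tp\right)$ takes each of the values $\pm1$ for at least one fifth of the $p\in\mathcal P$. Call $d$ **regular** if $\big|\sum_{u\le P^3}\chi(u)\big|\le P^{5/2}$ for every non-principal character $\chi$ modulo $d$.*

(i) *All $T(p^2)$ with $p\in\mathcal P$ induce the same operator $T$ on $\mathcal M$.*

(ii) *If $t\le X$ and some $p\in\mathcal P$ divides $t$ exactly once, then $t$ is balanced.*

(iii) *$S$ contains a balanced integer $t\ll1$.*

(iv) *The number of products of $j$ distinct primes of $\mathcal P$ that are not regular is $\lesssim P^{j-1}$.*

*Proof of Lemma 5.* Let $|w_u|\le1$, let $V\le X$, let $r$ be fixed, and suppose that $D^2\ll V^r$. The multiplicative large sieve [I-K, Theorem 7.13], applied to an $r$-th power, gives

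$$\sum_{d\le D}\ \sum_{\substack{\chi\bmod d\\ \text{primitive}}}\Big|\sum_{u\le V}w_u\chi(u)\Big|^{2r}\ll(D^2+V^r)\sum_{n\le V^r}\tau_r(n)^2\lesssim V^{2r},\tag{6}$$

where $\tau_r$ is the $r$-fold divisor function.

Let $\mathcal P_0$ be the set of admissible primes in $(P,2P]$. Choose $\mathcal P_1\subset\mathcal P_0$ with $|\mathcal P_1|\ge|\mathcal P_0|/H$ on which the action of $T(p^2)$ on $\mathcal M$ is constant. Call a square-free $m\le X$ *biased* if $\big|\sum_{p\in\mathcal P_1}\left(\frac mp\right)\big|>|\mathcal P_1|/2$.

Distinct $m$ give distinct primitive characters of conductor at most $4X$. So (6), with $V=2P$, $D=4X$ and $r$ a large constant, shows that there are $\lesssim1$ biased integers. Let $\mathcal P$ be $\mathcal P_1$ with their prime factors removed. Every $t\le X$ whose kernel is not biased is then balanced. This proves (i) and (ii).

Since $g$ is non-degenerate, we can fix, independently of $X$, elements of $S$ with kernels $m_1,\dots,m_{5H}$ such that each $m_i$ has a prime factor not dividing $Mm_1\cdots m_{i-1}$. By the prime number theorem for progressions, $\sum_{p\in\mathcal P_0}\left(\frac{m_im_{i'}}p\right)=o(|\mathcal P_0|)$ for $i\ne i'$. Bessel's inequality gives

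$$\sum_{i=1}^{5H}\Big|\sum_{p\in\mathcal P_1}\Big(\frac{m_i}p\Big)\Big|^2\le(1+o(1))|\mathcal P_0||\mathcal P_1|\le(H+o(1))|\mathcal P_1|^2.$$

Hence some $m_i$ is not biased, which proves (iii).

For (iv), replacing $\chi$ by the primitive character that induces it changes the sum by $O(P^2)$. Thus a product that is not regular has a divisor $d'$, with $i\ge1$ prime factors, that carries a primitive character whose sum exceeds $\frac12P^{5/2}$ in absolute value. The Pólya–Vinogradov inequality excludes $i\le2$. For $i\ge3$, apply (6) with $V=P^3$, $D=(2P)^i$ and $r=\lceil2i/3\rceil\le i-1$. This leaves $\lesssim P^{i-1}$ choices for $d'$, and each has $O(P^{j-i})$ cofactors.

Q.E.D. Lemma 5

A *$j$-pair* is a pair $(b_1,b_2)$ of coprime integers, each a product of $j$ distinct primes of $\mathcal P$. We always write $b=b_1b_2$. Given distinct primes $p_1,p_2\in\mathcal P$, put $Q=p_1p_2$ and

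$$\sum_nc^*(n)q^n:=\bar g\,\big|\big(T(p_1^2)-2U_{p_1^2}\big)\big(T(p_2^2)-2U_{p_2^2}\big).$$

Here the operators act on power series by the formula in (F4), and those at $p_1$ commute with those at $p_2$. That formula shows that $c^*(t)$ is a linear combination of the nine values $\bar c(tp_1^{2i_1}p_2^{2i_2})$ with $|i_1|,|i_2|\le1$. It also shows that, for $(t,Q)=1$,

$$c^*(t)=4\Big(\frac t{p_1}\Big)\Big(\frac t{p_2}\Big)\bar c(t)-2\Big(\Big(\frac t{p_1}\Big)+\Big(\frac t{p_2}\Big)\Big)c_1(t)+c_2(t),\tag{7}$$

where $c_i(t)$ is the $t$-th coefficient of $\bar g|T^i$. By Lemma 5(i), $c_i(t)$ does not depend on $p_1$ or $p_2$.

The next lemma turns rank into new elements of $S$, which are divisible by $Q$.

**Lemma 6.** *Let $(b_1,b_2)$ be a $j$-pair with $(b,Q)=1$, and let $a>2P$ be an admissible prime. Suppose that the matrices $B_\sigma$ formed from $\beta(n)=c^*(bn)$ have generic rank $\gtrsim P^j$. Then there is a $(b_1,b_2)$-matching of size $\gtrsim P^j$ whose elements satisfy*

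$$(n,bQ)=1,\qquad bQn\in S,\qquad n\ll abQ^2.$$

*Proof of Lemma 6.* For $w\in\mathbb P(a)$ and $\phi:\mathbb P(Q)\to\mathcal O$, define a matrix of modular forms

$$A_{w,\phi}:=\Bigg(\sum_{v\in\mathbb P(Q)}\phi(v)\,g_{a,bQ}[(x_1,x_2,v),w]\Bigg)_{x_1\in\mathbb P(b_1),\ x_2\in\mathbb P(b_2)}.$$

Let $\Phi$ be a finitely generated $\mathcal O$-module of such functions. Form the combination of the $A_{w,\phi}$ with indeterminate coefficients, where $w$ runs over $\mathbb P(a)$ and $\phi$ over generators of $\Phi$. Let $\rho(\Phi)$ be the rank of its reduction.

The $\rho\times\rho$ minors of this combination are polynomials in the indeterminates, and their coefficients are integral forms of weight $\rho\kappa$ on $\Gamma(MabQ)$. Let $\mathcal F_\rho(\Phi)$ be the $\mathcal O$-span of these coefficients. It does not depend on the generators, and it is unchanged by invertible $\mathcal O$-linear operations on rows or columns.

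By Lemma 3(i), an element $\gamma\in\Gamma$ sends $A_{w,\phi}$ to $\pm A_{w\gamma,\phi\gamma}$ with its rows and columns permuted. Here $\phi\gamma$ is the translate of $\phi$, and the permutations do not depend on $w$ or $\phi$. Together with (F1), this gives

$$\mathcal F_\rho(\Phi)|\gamma=\mathcal F_\rho(\Phi\gamma),\qquad\rho(\Phi\gamma)=\rho(\Phi).\tag{8}$$

For $p\mid Q$, let $\Phi_p$ be the module of functions on $\mathbb P(p)$ that have sum zero and vanish at $\infty$. From now on $\Phi:=\Phi_{p_1}\otimes\Phi_{p_2}$. It is stable under $\Gamma\cap\Gamma_0(Q)$. Since $Q\in\mathcal O^\times$, it is generated by the primitive additive characters of $\mathbb Z/Q$, extended by zero.

We first show that $\rho(\Phi)$ is large. Every function on $\mathbb P(p)$ with sum zero lies in $\Phi_p+\Phi_p'$, where $\Phi'_p$ is the translate of $\Phi_p$ whose members vanish at $0$. One such function is

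$$\phi_p:=\mathbf 1_{\mathbb P(p)}-(1+1/p)\,\mathbf 1_{\mathbb Z/p}.$$

So $\phi^*:=\phi_{p_1}\otimes\phi_{p_2}$ lies in a sum of four translates of $\Phi$. By (8) and the subadditivity of rank, $\rho(\mathcal O\phi^*)\le4\rho(\Phi)$.

Now take $x=(x_1,x_2)$ and $w$ finite. By Lemma 3(iii), summing over $\mathbb P(p)$ removes $p$ from the subscript and applies $pT(p^2)$ to $g$. By Lemma 3(ii), summing over $\mathbb Z/p$ removes $p$ and applies $pU_{p^2}$ to the expansion. Expand $\phi^*$ into four terms, and in each term carry out the sums of the first kind first. Since $1+1/p$ reduces to $2$, the $(x_1,x_2)$ entry of $A_{w,\phi^*}$ reduces to

$$\sum_nc^*(bn)\,\zeta^{yn}q^{n/ab}.$$

Here $\zeta$ is the reduction of $e^{2\pi i/ab}$, and $y\equiv x_1,x_2,w$ modulo $b_1,b_2,a$ respectively. Fourier inversion in $x_1$, $x_2$ and $w$ turns these submatrices into the $B_\sigma$, with $\xi=q^{1/ab}$. Therefore

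$$\rho:=\rho(\Phi)\gtrsim P^j.$$

Next we locate the terms. Use the primitive additive characters as generators of $\Phi$, and replace the finite rows and finite columns by their Fourier transforms. These are indexed by $r_1\in\mathbb Z/b_1$ and $r_2\in\mathbb Z/b_2$.

By Lemma 3(ii), the $(r_1,r_2)$ entry of $A_{w,\phi}$ is now a sum of unit multiples of $c(bQn)q^{n/abQ}$ if $w$ is finite, and of $c(bQn)q^{an/bQ}$ if $w=\infty$. Every $n$ that occurs satisfies

$$(n,Q)=1,\qquad n\equiv\lambda_1r_1\pmod{b_1},\qquad n\equiv\lambda_2r_2\pmod{b_2},$$

where the $\lambda_i$ are units that depend only on whether $w$ is finite.

By (8), the span $\mathcal F_\rho(\Phi)$ is stable under $\Gamma\cap\Gamma_0(Q)$, which has index $O(Q)$ in $\Gamma$. So Lemma 2 shows that some coefficient of some $\rho\times\rho$ minor has order $O(\rho Q)$. This coefficient is a signed sum of products of $\rho$ entries of the $A_{w,\phi}$, taken from distinct rows and distinct columns. One of these products has order $O(\rho Q)$. All orders are non-negative, so at least $\rho/2$ of its factors have order $O(Q)$.

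Discard the factors whose row or column is not finite, or for which $r_1$ or $r_2$ is not a unit. There are none if $j=0$, and $O(P^{j-1})$ otherwise. Divide the remaining factors into those with $w$ finite and those with $w=\infty$, and keep the larger group. The leading terms of these factors give the required integers $n$.

Q.E.D. Lemma 6

This matching is too small for the pair $(b_1p_1,b_2p_2)$ by a factor of $P$. We recover that factor from Lemma 1.

**Lemma 7.** *Let $\mathcal N'$ be a matching as in Lemma 6, with elements at most $X$, and suppose that $b_1p_1$ and $b_2p_2$ are regular. Consider the integers $nu^\nu$, where $n\in\mathcal N'$ and $u\nmid n$ is an admissible prime in $(P^3/2,P^3]$. They contain a $(b_1p_1,b_2p_2)$-matching of size $\gtrsim P^{j+1}$.*

*Proof of Lemma 7.* Put $m=|\mathcal N'|$. There are $\gtrsim mP^3$ pairs $(n,u)$. Take a maximal matching among the integers $nu^\nu$, and let $R$ be its size. Every $nu^\nu$ is congruent to one of its members modulo $b_1p_1$ or modulo $b_2p_2$. So for one of these moduli, say $d=b_ip_i$, at least half of the pairs have $nu^\nu$ in a set of $R$ residue classes. By the Cauchy–Schwarz inequality,

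$$m^2P^6\lesssim RW,$$

where $W$ counts the solutions of $nu^\nu\equiv n'u'^\nu\pmod d$ with $n,n'\in\mathcal N'$ and with $u,u'\le P^3$ any positive integers prime to $d$.

Only $O(1)$ characters $\chi$ modulo $d$ have $\chi^\nu$ principal. Since $d$ is regular and the elements of $\mathcal N'$ are distinct units modulo $d$,

$$W=\frac1{\varphi(d)}\sum_{\chi\bmod d}\Big|\sum_{n\in\mathcal N'}\chi(n)\Big|^2\Big|\sum_{u\le P^3}\chi^\nu(u)\Big|^2\ll\frac{m^2P^6}{\varphi(d)}+mP^5\ll mP^5.$$

The last step uses $\varphi(d)\gg b_iP\ge mP$. Hence $R\gtrsim mP$.

Q.E.D. Lemma 7

We can now finish the proof of the theorem. Suppose that $S(X)<X^{\frac34-\epsilon}$ for some large $X$. We prove the following assertion by induction on $j$.

$(\mathrm H_j)$ *There are $\gtrsim P^{2j}$ $j$-pairs $(b_1,b_2)$, each having a $(b_1,b_2)$-matching $\mathcal N$ of size $\gtrsim P^j$ such that, for every $n\in\mathcal N$, the integer $bn$ lies in $S$, is balanced, and is at most $X_0$.*

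Lemma 5(iii) gives $(\mathrm H_0)$. Assume $(\mathrm H_j)$, and let $S_b$ be the number of multiples of $b$ in $S\cap[1,X]$. A positive integer up to $X$ is divisible by $b$ for only $O(1)$ $j$-pairs. So the sum of $S_b$ over all $j$-pairs is $O(S(X))$, and $(\mathrm H_j)$ implies

$$P^{3j}\lesssim X^{\frac34-\epsilon}.\tag{9}$$

It also follows that at least half of the pairs in $(\mathrm H_j)$ satisfy $S_b\lesssim X^{\frac34-\epsilon}P^{-2j}$. Fix one of these, with its matching $\mathcal N$.

Let $n\in\mathcal N$ and $t=bn$. Since $4\bar c(t)\ne0$, the right side of (7) is nonzero for at least one of the four choices of the two signs. Since $t$ is balanced, a proportion at least $\frac1{25}-o(1)$ of the pairs $(p_1,p_2)$ have $(t,Q)=1$ and $c^*(t)\ne0$. By averaging, for at least $\frac1{60}$ of the pairs $(p_1,p_2)$, these two conditions hold for at least $\frac1{60}$ of the $n\in\mathcal N$. Fix such a pair $(p_1,p_2)$. In particular $(b,Q)=1$.

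We apply Lemma 4 with $\beta(n)=c^*(bn)$ and $Y=X_0/b$. We may take $m\gtrsim P^j$. Since $X_0Q^2\le X$, the description of $c^*$ before (7) lets us take $E_0=9S_b+1$. Put

$$A:=X^{\frac34-\epsilon}P^{2-3j}.$$

Then $E_0/m\lesssim A/P^2$, and $A\gtrsim P^2$ by (9). So $(A,2A]$ contains enough admissible primes, and Lemma 4 provides one, $a>2P$, for which the $B_\sigma$ have generic rank $\gtrsim P^j$.

Lemma 6 now gives a matching $\mathcal N'$. By (9) we have $P^j\le X^{1/4}$. Hence, for $n\in\mathcal N'$ and $u\le P^3$,

$$bQnu^\nu\ll ab^2Q^3P^{3\nu}\ll X^{\frac34-\epsilon}P^{j+8+3\nu}\le XP^{-5},$$

and so $bQnu^\nu\le X_0$.

If $b_1p_1$ and $b_2p_2$ are regular, Lemma 7 gives a $(b_1p_1,b_2p_2)$-matching of size $\gtrsim P^{j+1}$ consisting of integers $nu^\nu$. For each of them, $bQnu^\nu$ lies in $S$ by Lemma 1. It is divisible exactly once by $p_1$, so it is balanced by Lemma 5(ii).

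We had $\gtrsim P^{2j+2}$ choices of $(b_1,b_2,p_1,p_2)$, and each $(j+1)$-pair arises from $O(1)$ of them. By Lemma 5(iv), regularity fails for only $\lesssim P^{2j+1}$ pairs. This proves $(\mathrm H_{j+1})$.

After a bounded number of steps we reach a $j$ with $P^j>X^{1/4}$, which contradicts (9).

Q.E.D. Theorem 1

*Proof of Corollary 1.* Suppose that the set is infinite, so that $g$ is non-degenerate at $\ell$. Let $\mathcal K$ be the set of kernels of elements of $S$. Take $0<\epsilon<\frac14$. If $\#(\mathcal K\cap[1,Y])<Y^{\frac34-\epsilon}$ throughout the range $X^{\frac12-\epsilon}\le Y\le X$, then partial summation gives

$$S(X)\le\sum_{m\in\mathcal K,\ m\le X}\sqrt{X/m}\ll X^{\frac34-\frac\epsilon2}.$$

For large $X$ this contradicts Theorem 1. So $\mathcal K$ is abundant.

Forms of weight $\frac12$ are supported on finitely many square classes [S-S], so $k\ge1$. The operators $T(p^2)$ then preserve integrality, and their eigenvalues are algebraic integers. The Hecke relations show that, for square-free $m$, each $c(mn^2)$ is $c(m)$ times an algebraic integer. Thus $\mathcal K$ is exactly the set of square-free elements of $S$. The last assertion follows from [O-S, Theorem 1].

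Q.E.D.

*Proof of Corollary 2.* The form $\Theta^3$ is an eigenform. By (1) and the proof of Corollary 1, it suffices to show that it is non-degenerate at $\ell$. Suppose that only the kernels $m_1,\dots,m_s$ occur.

Choose a prime $p$ with $p\equiv-4\pmod\ell$, and with $p\equiv-1$ modulo $8$ and modulo every odd prime other than $\ell$ that divides $m_1\cdots m_s$. Then $-p$ is the square of a unit modulo each $4m_i$, so $\left(\frac{-m_i}p\right)=-1$. Hence $p$ is not of the form $m_ix^2+y^2$. Jacobi's four square theorem now gives

$$8(p+1)=\sum_{y\in\mathbb Z}r(p-y^2)\equiv0\pmod\ell.$$

This is false, because $8(p+1)\equiv-24\pmod\ell$ and $\ell\ge5$.

Q.E.D.

*Proof of Corollary 3.* Changing the period affects only finitely many $\ell$. For a suitable period, [O-S, proof of Corollary 1] uses Waldspurger's theorem to construct a good eigenform with algebraic integer coefficients such that $c(D_0)^2$ is either $0$ or $\pm L(f_D,k)D_0^{k-\frac12}/\Omega$ whenever $(-1)^kD>0$. Every square-free $m>1$ equals $D_0$ for such a $D$. Now apply Corollary 1.

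Q.E.D.

**Remark 1.** The part of $g$ supported on an arithmetic progression is again a modular form of half-integral weight. So Theorem 1 holds within every progression on which $g$ is non-degenerate.

**Remark 2.** The first half of the proof of Corollary 1 does not need $g$ to be an eigenform. For every non-degenerate $g$, the kernels of the elements of $S$ form an abundant set.

## 3. EXAMPLES

**Example 1.** Tunnell's eigenform $\eta(8z)\eta(16z)\Theta(2z)=\sum c(n)q^n$ governs the curves $y^2=x^3-m^2x$ for odd square-free $m$. Let $\ell$ be an odd prime. In [O-S, Example 1] it is shown that $\ell\nmid c(m)$ for infinitely many such $m$. For these $m$, as explained there, Rubin's theorem implies that the curve has rank $0$ and that its Tate–Shafarevich group has no element of order $\ell$. By Corollary 1, these $m$ form an abundant set for every odd $\ell$.

**Example 2.** An eigenform that is not a theta series can still be degenerate at some primes. Put $G_4=\frac1{240}+\sum_{n\ge1}\sigma_3(n)q^n$. The form of weight $\frac{13}2$ that Kohnen and Zagier [K-Z] attach to $\Delta$ is

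$$\frac{60}{2\pi i}\big(2G_4(4z)\Theta'(z)-G_4'(4z)\Theta(z)\big)=q-56q^4+120q^5-240q^8+\cdots.$$

The formula shows that it is congruent to $\sum_{n\ge1}n^2q^{n^2}$ modulo $60$. Thus $S(X)\asymp\sqrt X$ for $\ell=2,3,5$. By [O-S, Example 2] the form is non-degenerate at all large $\ell$, and for those primes Theorem 1 gives $S(X)\ge X^{\frac34-\epsilon}$ for large $X$.

## 4. CONCLUDING REMARKS

These results fall short of the expected truth in two ways.

First, the corollaries give the exponent $\frac34$ at some point of each long range $[X^{\frac12-\epsilon},X]$, and not at every point. Theorem 1 alone cannot give more, since the integers up to $X$ with kernel at most $\sqrt X$ already number about $X^{3/4}$. In particular, Corollary 2 does not replace the bound of [K-O] as an estimate valid for all $X$.

Second, $\frac34$ is the limit of this method. A $(b_1,b_2)$-matching has at most $\sqrt b$ elements. Sturm's bound locates multiples of $b$ only within a range of length at least $b^2$, which forces $b\le\sqrt X$. So at most about $\sum_{b\le\sqrt X}\sqrt b\asymp X^{3/4}$ coefficients can be found in this way. The following statement, a form of the expectation recorded in [B-G-S], is not proved here.

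**Conjecture.** If $\ell$ is odd and $g$ is non-degenerate at $\ell$, then $S(X)\gg X$.
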